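\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{xcolor}
\usepackage{tikz}
\usepackage{hyperref}

\definecolor{darkblue}{rgb}{0,0,0.7}
\hypersetup{colorlinks=true,citecolor=darkblue,linkcolor=darkblue,urlcolor=darkblue}
\newcommand\defn[1]{\emph{\textcolor{darkblue}{#1}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{figure}{section}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\la}{\lambda}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bphi}{\bar\phi}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SI}{\mathrm{SI}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title{On stretched Littlewood--Richardson polynomials}
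\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2004, King, Tollu and Toumazet conjectured that only finitely many stretched
Littlewood--Richardson polynomials $f(N)=c^{N\nu}_{N\la,N\mu}$ take a given value $f(1)=k$,
and that exactly two take the value~$3$. Garber, Pak and Slonim recently settled the special
case of Kostka numbers. We prove both conjectures in full, with an explicit bound on $f(N)$
in terms of $k$ and $N$, and extend them to semi-invariants of all acyclic quivers.
The proof compares a finely subdivided hive with its restriction to a coarse lattice.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
The \defn{Littlewood--Richardson {\rm(LR)} coefficient} $c^\nu_{\la,\mu}$ is the multiplicity of the
Schur function $s_\nu$ in the product $s_\la s_\mu$. Multiplying all parts by an integer $N\ge1$ gives
\[
f^\nu_{\la,\mu}(N)\ :=\ c^{N\nu}_{N\la,N\mu}\,.
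\]
This function is a polynomial in $N$ \cite{DW02,Ras04}, called the \defn{stretched LR polynomial}.

King, Tollu and Toumazet (KTT) conjectured that its value at $N=1$ determines it up to finitely
many possibilities, whatever the lengths and sizes of the partitions \cite[Conj.~3.3]{KTT04}.
We prove this conjecture in an effective form.

\begin{thm}[{\rm KTT finiteness conjecture}]\label{t:finite}
If $c^\nu_{\la,\mu}=k$, then
\[
f^\nu_{\la,\mu}(N)\ \le\ (N+1)^{2^{54k}}\qquad\text{for all }N\ge1.
\]
Consequently, for every $k\in\N$ the set of polynomials
$\bigl\{f^\nu_{\la,\mu}\,:\,c^\nu_{\la,\mu}=k\bigr\}$ is finite.
\end{thm}

The same conjecture lists the polynomials for $k\le 3$. The lists for $k\le2$ are known to be
correct, and we confirm the last one.

\begin{thm}[{\rm KTT conjecture for $k=3$}]\label{t:k3}
If $c^\nu_{\la,\mu}=3$, then
\[
f^\nu_{\la,\mu}(N)\,=\,2N+1\qquad\text{or}\qquad f^\nu_{\la,\mu}(N)\,=\,\binom{N+2}{2}.
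\]
\end{thm}

For Kostka numbers, which form a subfamily of the LR coefficients, the finiteness and the case
$k=3$ are the main results of Garber, Pak and Slonim \cite{GPS26}. They ask in
\cite[\S8.2]{GPS26} whether the set $L(k):=\{c^{2\nu}_{2\la,2\mu}:c^\nu_{\la,\mu}=k\}$ is bounded,
and note that this was unknown already for $k=3$. The theorems above show that every $L(k)$ is
bounded, and that $L(3)$ contains no values other than $5$ and~$6$.

\subsection{Quiver semi-invariants}
Let $Q$ be a quiver without oriented cycles, with vertex set $Q_0$. Let $\beta\in\N^{Q_0}$ and
$\theta\in\Z^{Q_0}$. The group $\prod_x\GL(\beta(x),\cc)$ acts on the space of complex
representations of $Q$ with dimension vector $\beta$. Denote by $\SI(Q,\beta)_\theta$ the space of
polynomial functions on it that transform by the character $\prod_x\det(g_x)^{\theta(x)}$, and put
\[
f_{Q,\beta,\theta}(N)\ :=\ \dim\SI(Q,\beta)_{N\theta}\qquad(N\ge1).
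\]
Derksen and Weyman showed that these functions are polynomials, and that they include all
stretched LR polynomials \cite{DW00,DW02}. Our results hold in this generality.

\begin{thm}\label{t:quiver}
Let $Q$ be a quiver without oriented cycles, and let $k=\dim\SI(Q,\beta)_\theta$.
\begin{enumerate}
\item We have $f_{Q,\beta,\theta}(N)\le(N+1)^{2^{54k}}$ for all $N\ge1$. For each $k$, only finitely
many polynomials $f_{Q,\beta,\theta}$ occur as $Q$, $\beta$ and $\theta$ vary.
\item If $k=3$, then $f_{Q,\beta,\theta}(N)$ is $2N+1$ or $\binom{N+2}{2}$.
\end{enumerate}
\end{thm}

Part (2) was conjectured by Chindris, see \cite[Conj.~1.1]{Pra26}.

\subsection{Prior work and related results}
For $k=0,1,2$, the stretched LR polynomial equals $0$, $1$ and $N+1$, respectively. These
statements are the saturation theorem of Knutson and Tao \cite{KT99}, Fulton's conjecture as proved
by Knutson, Tao and Woodward \cite{KTW04}, and a theorem of Ikenmeyer \cite{Ike16}. Their quiver
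versions are due to Derksen and Weyman \cite{DW00}, to Belkale, Derksen and Weyman
\cite[Appendix]{DW11}, and to Sherman \cite{She17}.

For $k\ge3$, the results known to us concern Kostka numbers. Prasad \cite{Pra26} treated $k=3$ for
rectangular shapes, and \cite{GPS26} treats all shapes and all $k$. The argument in \cite{GPS26}
uses positivity of the $h^*$-vector to bound the degree by $k-1$, and then reduces to partitions of
bounded length. This degree bound is false for LR coefficients: Chaput and Ressayre \cite{CR22}
give an example with $k=6$ and degree~$6$. Our proof uses neither $h^*$-vectors nor a reduction
of the length.

We borrow several ideas from earlier work on hives. Perturbing a hive along a closed curve that
passes straight through flat rhombi comes from \cite{KT99} and Buch's exposition \cite{Buc00}.
Working with slopes, and moving the nonintegral ones, follows Karzanov \cite{Kar04}. The walks in
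Section~\ref{s:slopes} are close to the turn cycles of B\"urgisser and Ikenmeyer \cite{BI13,Ike16}.
Conjugates of stretched partitions are used in \cite{CDW07,CR22}, and hives are glued together to
describe quiver multiplicities in \cite{CCK25}.

\subsection{Proof outline}
We treat LR coefficients and quivers together, by working with sums of products of LR coefficients
indexed by a trivalent \emph{network} $\Gamma$, see \S\ref{ss:net}. Each network has a stretching
function $f_\Gamma(N)$, and the theorems follow from the next two lemmas.

\begin{lemma}[{\rm Main Lemma}]\label{l:main}
If $f_\Gamma(1)=k$, then $f_\Gamma(N)\le(N+1)^{2^{54k}}$ for all $N\ge1$.
\end{lemma}

\begin{lemma}\label{l:three}
If $f_\Gamma(1)=3$, then $f_\Gamma(N)=O(N^2)$ and $f_\Gamma(2)\le6$.
\end{lemma}

After all partitions are conjugated, stretching refines the grid of a hive and leaves its boundary
values unchanged. Thus $f_\Gamma(N)$ counts concave functions $\phi$ with integer slopes on a grid
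of mesh $1/N$. We show that the restriction of $\phi$ to the grid of mesh $1$ lies in a
\emph{lattice} polytope $Z_\phi$ of hives, which has at most $k$ lattice points. The unit edges
on which $\phi$ is not affine form a graph with cycle rank $\dim Z_\phi\le k-1$, and $\phi$ can be
recovered from a lattice point of $Z_\phi$ and its slopes on fewer than $2k$ unit triangles. Finally,
these slopes lie in a bounded range, since otherwise a closed walk produces more than $k$ integer hives.

\subsection{Structure of the paper}
Section~\ref{s:defs} introduces networks and hives. Section~\ref{s:skel} constructs the graph and the
polytope attached to a hive, and Section~\ref{s:slopes} bounds the slopes. Lemmas~\ref{l:main}
and~\ref{l:three} are proved in Sections~\ref{s:main} and~\ref{s:three}, and the theorems are deduced in
Section~\ref{s:thms}. Section~\ref{s:final} discusses what remains open.

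\section{Basic definitions and notation}\label{s:defs}

\subsection{Networks}\label{ss:net}
Let $\N=\{0,1,2,\ldots\}$, and let $\la'$ denote the conjugate of a partition $\la$.
A \defn{network} $\Gamma$ is a finite directed graph without loops, whose arcs we call \defn{wires},
with a partition $\rho^e$ on each wire $e$. Every vertex has degree one or three. The vertices of degree
three are called \defn{nodes}. We require that no node is a source or a sink, and that every wire meets
a node. A wire is \defn{inner} if it joins two nodes, and \defn{outer} otherwise.

At a node $v$, two wires $e_1(v),e_2(v)$ are both incoming or both outgoing. Call the third wire
$e_3(v)$. Define
\[
c(\Gamma)\ :=\ \sum_{(\la^e)}\ \prod_{v}\ c^{\la^{e_3(v)}}_{\la^{e_1(v)},\,\la^{e_2(v)}}\,,
\]
where $\la^e=\rho^e$ on outer wires, and $\la^e$ runs over all partitions contained in $\rho^e$ on inner
wires. Let $N\Gamma$ and $\Gamma'$ be obtained by replacing each $\rho^e$ with $N\rho^e$ and $(\rho^e)'$,
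respectively, and put
\[
f_\Gamma(N)\ :=\ c(N\Gamma).
\]
A network with one node gives a stretched LR polynomial. The standard symmetry
$c^{\nu'}_{\la',\mu'}=c^\nu_{\la,\mu}$ implies $c(\Gamma')=c(\Gamma)$.

\subsection{Hives}
A \defn{panel} is an equilateral triangle $ABC$ of integer side $m$, cut into \defn{unit triangles}.
Sides of unit triangles are called \defn{edges}. We write $pq$ for an edge and $(p,q)$ for a directed
edge. The \defn{slope} of a function on a directed segment is its increment divided by the length.
Functions on a panel are always taken up to an additive constant.

We use the hive rule \cite{KT99,Buc00}: \emph{if $\la,\mu,\nu$ have at most $m$ parts, then
$c^\nu_{\la,\mu}$ is the number of concave functions on a panel that are affine on unit triangles, have
integer slopes on all edges, and have successive slopes $\la$, $\mu$, $\nu$ along $AB$, $BC$, $AC$.}

Fix a network $\Gamma$ and an integer $m\ge1$ with $m\ge\rho^e_1$ for all $e$. Take one panel for
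each node $v$, and assign its directed sides $AB$, $BC$, $AC$ to $e_1(v)$, $e_2(v)$, $e_3(v)$.
For each inner wire, glue the two sides assigned to it, preserving their directions.
Orient each panel so that its boundary runs along the sides of incoming wires and against the sides
of outgoing wires. These orientations are compatible with the gluing. Edges on the sides of outer wires
are called \defn{outer}. Every other directed edge has one unit triangle on its left and one on its right.

The $i$-th edge on the side assigned to a wire $e$ has a \defn{range}: this is $\{(\rho^e)'_i\}$ if $e$ is
outer, and the interval $[0,(\rho^e)'_i]$ if $e$ is inner.

For $N\ge1$, cut each unit triangle into \defn{small triangles} of side $1/N$, bounded by
\defn{small edges}. An \defn{$N$-hive} consists of a concave function on each panel, affine on small
triangles, such that the slopes on glued small edges agree, and the slope of each small edge on a
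directed side lies in the range of the edge containing it. Let $\cH_N$ be the set of $N$-hives with
integer slopes on all small edges. Note that $\cH_1\subseteq\cH_N$.

Let $V$ be the space of real functions $\psi$ on directed edges satisfying $\psi(q,p)=-\psi(p,q)$, and
$\psi(p,q)=\psi(p,r)+\psi(r,q)$ for each unit triangle $pqr$. We regard $\psi$ also as the function on the
panels that is affine on unit triangles and has these slopes. Let $V_\Z\subset V$ be the lattice of
integer points. The $1$-hives form a rational polytope $P\subset V$, with $P\cap V_\Z=\cH_1$.

The partition $(N\rho)'$ is obtained from $\rho'$ by repeating each part $N$ times. The hive rule
therefore gives
\begin{equation}\label{eq:count}
|\cH_N|\,=\,c\bigl((N\Gamma)'\bigr)\,=\,f_\Gamma(N)\qquad\text{and}\qquad |NP\cap V_\Z|\,=\,f_{\Gamma'}(N).
\end{equation}
From now on $k:=f_\Gamma(1)=|P\cap V_\Z|$.

\subsection{Rhombi and initial slopes}
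A \defn{rhombus} $R=(p,q;r,r')$ is the union of two unit triangles $pqr$ and $pqr'$ in the \emph{same}
panel, see Figure~\ref{f:rh}. The edge $pq$ is its \defn{diagonal}. For $\psi\in V$, put
\[
\delta_R(\psi)\,:=\,\psi(p,q)-\psi(p,r)-\psi(p,r')\,=\,\psi(r,q)+\psi(r',p)\,=\,\psi(r,p)+\psi(r',q).
\]
Then $\psi$ is concave on all panels if and only if $\delta_R(\psi)\ge0$ for all $R$. We call $R$
\defn{flat} for $\psi$ if $\delta_R(\psi)=0$.

\begin{figure}[ht]
\begin{tikzpicture}[scale=1.45,>=stealth]
\coordinate[label=left:$p$] (p) at (0,0);
\coordinate[label=right:$q$] (q) at (1,0);
\coordinate[label=above:$r$] (r) at (0.5,0.866);
\coordinate[label=below:$r'$] (s) at (0.5,-0.866);
\draw (p)--(q);
\draw[->,thick] (p)--(r); \draw[->,thick] (r)--(q);
\draw[->,thick] (q)--(s); \draw[->,thick] (s)--(p);
\begin{scope}[xshift=3cm]
\draw (0,0)--(1,0);
\draw[thick] (0,0)--(0.5,0.866)--(1,0)--(0.5,-0.866)--cycle;
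\draw[darkblue,very thick] (0.1,-0.693)--(0.9,0.693);
\draw[darkblue,very thick] (0.9,-0.693)--(0.1,0.693);
\end{scope}
\end{tikzpicture}
\caption{A rhombus, with its sides directed so that it lies on their right, and the two strands of a
skeleton at a crossing.}\label{f:rh}
\end{figure}

Fix $\phi\in\cH_N$. Its concavity has the following consequence.
\begin{itemize}
\item[(M)] Let $\xi,\eta$ be unit vectors parallel to edges and forming an angle of $60^\circ$.
If a small edge of direction $\xi$ is translated within a panel by $\xi/N$ or $\eta/N$, then its slope
does not increase.
\end{itemize}
Let $\bphi(p,q):=\phi(q)-\phi(p)$. By (M), we have $\bphi\in P$. Let $\sigma(p,q)\in\Z$ be the
\defn{initial slope} of $\phi$ on $(p,q)$, that is, the slope on its first small edge. Again by (M):
\begin{align}
&\text{in a unit triangle $pqr$, all slopes in direction $q-p$ lie in $[-\sigma(q,p),\sigma(p,q)]$;}\label{eq:tri}\\
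&\text{in a rhombus $(p,q;r,r')$, all slopes in direction $q-r$ lie in $[-\sigma(r',p),\sigma(r,q)]$.}\label{eq:rho}
\end{align}
In the same way, the slopes in a panel are bounded by those on its sides. So the number of possible
functions $\sigma$ is bounded independently of $N$.

For $\psi\in V$, define the \defn{excess} of $\phi$ over $\psi$ by
\[
z_\psi(p,q)\ :=\ \sigma(p,q)-\psi(p,q).
\]
The sum $n(pq):=z_\psi(p,q)+z_\psi(q,p)\in\N$ does not depend on $\psi$. It vanishes exactly when $\phi$ is
affine on $pq$. The excess $z_{\bphi}$ is then zero in both directions, and otherwise it is positive in
both directions.

\begin{lemma}\label{l:local}
Let $\psi\in V$ and $z=z_\psi$. For every unit triangle $pqr$ and every rhombus $R=(p,q;r,r')$,
\begin{align}
z(p,q)\ &\le\ z(p,r)+z(r,q),\tag{T}\label{T}\\
\delta_R(\psi)\ &\ge\ z(p,r)+z(p,r')-z(p,q).\tag{R}\label{R}
\end{align}
Suppose in addition that $z\ge0$. Then:
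\begin{enumerate}
\item if $\delta_R(\psi)\ge0$ for all $R$, then $\psi\in P$;
\item if two rhombi $(p,q;r,r')$ and $(p,r;q,q')$ are flat for $\psi$, then $z(p,r')=z(p,q')=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the small triangle at the corner $p$ of $pqr$, the slope in direction $q-r$ is
$\sigma(p,q)-\sigma(p,r)$. This is at most $\sigma(r,q)$ by \eqref{eq:tri}, which gives \eqref{T}.
Concavity across the first small edge of $(p,q)$ says that $\sigma(p,q)\ge\sigma(p,r)+\sigma(p,r')$,
which is \eqref{R}. If $z\ge0$, then $\psi(p,q)$ lies between the first and last slopes of $\phi$ on $(p,q)$,
so $\psi$ respects the ranges. This proves (1). For (2), add the inequalities \eqref{R} for the two
rhombi to get $0\ge z(p,r')+z(p,q')$.
\end{proof}

Any two distinct rhombi sharing a unit triangle can be labelled as in part~(2). Then $pr'$ is a side of
the first rhombus, and $pq'$ is a side of the second.

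\section{Skeletons and lattice polytopes}\label{s:skel}

\subsection{Skeletons}
Let $E$ be a set of edges, none of them outer, and let $F$ be a set of rhombi. A \defn{crossing} is a
rhombus in $F$ with all four sides in $E$. The pair $(E,F)$ is \defn{admissible} if:
\begin{enumerate}
\item[(a)] no unit triangle has exactly one side in $E$;
\item[(b)] two opposite sides of a rhombus in $F$ are both in $E$ or both outside $E$;
\item[(c)] a crossing shares no unit triangle with another rhombus in $F$.
\end{enumerate}

The \defn{skeleton} $K(E,F)$ of an admissible pair is the following graph. It has one vertex for each
unit triangle that has a side in $E$ and lies in no crossing. It also has two vertices for each crossing,
one for each pair of opposite sides. Its edges are the members of $E$ other than the diagonals of
crossings. Such an edge joins the two vertices that it borders, one on either side. Thus the skeleton
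passes through a crossing in two strands that do not meet.

By (a), every vertex has degree two or three. A vertex of degree three is a unit triangle, which we call
a \defn{fork}. A component without forks is a \defn{circle}. A \defn{branch} is either a circle, or a path
from a fork to a fork (possibly the same one) through vertices of degree two. To \defn{direct} a branch,
choose a way to travel along it, and direct each of its edges so that it is crossed from right to left.

Let $h$ be the cycle rank of the skeleton. A component of cycle rank $h'\ge2$ has $2(h'-1)$ forks and
$3(h'-1)$ branches, and the other components are circles. Hence
\begin{equation}\label{eq:euler}
\#\{\text{forks}\}+\#\{\text{circles}\}\,\le\,2h,\qquad \#\{\text{branches}\}\,\le\,3h.
\end{equation}

Let $U(E,F)$ be the space of all $u\in V$ such that $\delta_R(u)=0$ for $R\in F$, and $u$ vanishes on every
edge that is neither in $E$ nor the diagonal of a crossing.

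\begin{lemma}\label{l:cycle}
Let $(E,F)$ be admissible. Restriction to the edges of the skeleton identifies $U(E,F)$ with the space of
circulations on $K(E,F)$, so $\dim U(E,F)=h$. If $E\ne\varnothing$, then $U(E,F)$ contains a nonzero integer
vector with all entries in $[-2,2]$.
\end{lemma}

\begin{proof}
Regard $u(p,q)$ as the flow across $(p,q)$ from right to left. Conservation at a unit triangle is the
relation defining $V$. Conservation at either vertex of a crossing $R$ is the equation $\delta_R(u)=0$.
So each $u\in U(E,F)$ gives a circulation, and is determined by it.

Conversely, take a circulation. On the diagonal of a crossing $(p,q;r,r')$, put
$u(p,q):=u(p,r)+u(r,q)=u(p,r')+u(r',q)$. Put $u:=0$ on the remaining edges. Then $u\in V$, and all
crossings are flat for $u$. By (b), any other $R\in F$ has two opposite sides outside $E$. By (c), they are
not diagonals of crossings, so $\delta_R(u)=0$.

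If $E\ne\varnothing$, the skeleton is nonempty with minimum degree at least two, so it contains a cycle.
The unit flow around this cycle gives the required vector.
\end{proof}

\subsection{The skeleton of a hive}
For $\phi\in\cH_N$, let $E_\phi$ be the set of edges on which $\phi$ is not affine, and let $F_\phi$ be the
set of rhombi that are flat for $\bphi$. We need two observations.
\begin{enumerate}
\item[(i)] \emph{If a unit triangle $pqr$ has $qr\notin E_\phi$, then the slope of $\phi$ in direction $r-q$ is
constant on it.} Indeed, the interval given by \eqref{eq:tri} is a single point.
\item[(ii)] \emph{If $(p,q;r,r')\in F_\phi$, and $\xi=q-r$, $\eta=p-r$, then}
\[
\phi(r+s\xi+t\eta)\,=\,\phi(r+s\xi)+\phi(r+t\eta)-\phi(r)\qquad(0\le s,t\le1).
\]
Indeed, opposite sides of the rhombus have equal average slopes. So by (M) the slope in direction $\xi$
does not change under translation along $\eta$.
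\end{enumerate}

\begin{lemma}\label{l:adm}
For every nonempty $\cS\subseteq\cH_N$, the pair $E=\bigcup_{\phi\in\cS}E_\phi$,
$F=\bigcap_{\phi\in\cS}F_\phi$ is admissible.
\end{lemma}

\begin{proof}
Hives are affine on outer edges. By (i), a hive that is affine on two sides of a unit triangle is affine on
the whole triangle. This gives (a), and (ii) gives (b). If two rhombi of $F$ share a unit triangle, apply
Lemma~\ref{l:local}(2) with $\psi=\bphi$ for each $\phi\in\cS$. The sides $pr'$ and $pq'$ lie outside every
$E_\phi$, so neither rhombus is a crossing.
\end{proof}

The \defn{profile} of a function on a directed edge is the sequence of its slopes on the $N$ small edges.
The profile of $\phi-\psi$ on $(p,q)$ decreases weakly from $z_\psi(p,q)$ to $-z_\psi(q,p)$.

\begin{lemma}\label{l:transport}
Let $(E,F)$ be admissible, with $E_\phi\subseteq E$ and $F\subseteq F_\phi$. Suppose that $\psi\in V$ agrees with
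$\bphi$ outside $E$, and that all rhombi in $F$ are flat for $\psi$. Put $w:=\phi-\psi$. Then:
\begin{enumerate}
\item $w$ has the same profile on all edges of a directed branch, so $z_\psi$ is constant on it;
\item $w$ is determined by its slopes inside the forks and its profile on one edge of each circle.
\end{enumerate}
\end{lemma}

\begin{proof}
If $qr\notin E$, then by (i) the function $w$ is constant on each segment in $pqr$ parallel to $qr$. Its
profiles on $(p,q)$ and $(p,r)$ are therefore equal, and they determine its slopes in $pqr$. On a crossing,
$w$ satisfies the identity in (ii). Its profiles on opposite sides, taken with the same direction, are
therefore equal, and the profiles on the sides determine its slopes in the crossing. This proves (1).
Part (2) follows, since every branch other than a circle contains a side of a fork, and every unit triangle
is a fork, lies in a crossing, or has a side outside~$E$.
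\end{proof}

Write $K_\phi:=K(E_\phi,F_\phi)$ and $U_\phi:=U(E_\phi,F_\phi)$, and let $h_\phi$ be the cycle rank of $K_\phi$.
By \eqref{R} with $\psi=\bphi$, the diagonals of its crossings lie in $E_\phi$. So all vectors in $U_\phi$ vanish
outside $E_\phi$, and Lemma~\ref{l:transport} applies to $K_\phi$ and to every $\psi\in\bphi+U_\phi$.

\begin{ex}
Let $\la=\mu=(2,1)$ and $\nu=(3,2,1)$, so that $k=2$. There is one panel of side $3$, with one interior lattice
point. If $\phi\in\cH_N$ is not one of the two hives in $\cH_1$, then (a) forces $E_\phi$ to consist of the six
edges at this point. The skeleton $K_\phi$ is a circle around it.
\end{ex}

\subsection{The polytope of a hive}
For $\phi\in\cH_N$, define
\[
Z_\phi\,:=\,\bigl\{\psi\in V\,:\,z_\psi\ge0,\ \ \delta_R(\psi)\ge0\text{ for all }R,\ \
\delta_R(\psi)=0\text{ for }R\in F_\phi\bigr\}.
\]
We have $\bphi\in Z_\phi\subseteq P$ by Lemma~\ref{l:local}(1). The polytope $P$ may have nonintegral vertices,
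but $Z_\phi$ does not.

\begin{lemma}\label{l:lattice}
The polytope $Z_\phi$ has integer vertices. Its affine hull is $\bphi+U_\phi$, and $\bphi$ lies in its relative
interior. In particular, $k\ge1$ and $h_\phi\le k-1$.
\end{lemma}

\begin{proof}
Let $\psi$ be a vertex. Let $E$ be the set of edges on which $\psi$ is not an integer, and let $F$ be the set
of rhombi that are flat for $\psi$. No outer edge lies in $E$, and (a) and (b) are clear. Since $\sigma$ is
integral, $z_\psi$ is positive in both directions on $E$. So (c) follows from Lemma~\ref{l:local}(2).
By \eqref{R}, $z_\psi$ is also positive in both directions on the diagonals of crossings.

It follows that $\psi\pm\varepsilon u\in Z_\phi$ for every $u\in U(E,F)$ and all small $\varepsilon$. As $\psi$
is a vertex, $U(E,F)=0$. By Lemma~\ref{l:cycle}, we get $E=\varnothing$.

Every point of $Z_\phi$ agrees with $\bphi$ outside $E_\phi$, because $n(pq)=0$ there. Hence
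$Z_\phi\subseteq\bphi+U_\phi$. Conversely, each constraint that is tight at $\bphi$ is tight on all of
$\bphi+U_\phi$. This proves the second statement. Thus $Z_\phi$ has dimension $h_\phi$, and has at least
$h_\phi+1$ vertices, all in $P\cap V_\Z$.
\end{proof}

\section{Bounding the slopes}\label{s:slopes}

In this section we fix $\phi\in\cH_N$ and an integer point $\psi\in Z_\phi$, and write $z=z_\psi$. We first show
that the large values of $z$ cannot be separated from the others by a gap.

\begin{lemma}\label{l:gap}
Let $t\ge4k$. If $z$ takes no value in $(t,2t]$, then $z\le t$ on all directed edges.
\end{lemma}

\begin{proof}
Call $(p,q)$ \defn{heavy} if $z(p,q)>t$, in which case $z(p,q)>2t$. Let
$F:=\{R:\delta_R(\psi)\le t\}$. Assuming that a heavy edge exists, we construct a nonzero $u\in V_\Z$ such that
\begin{equation}\label{eq:u}
|u|\le2,\qquad u(p,q)>0\text{ only if $(p,q)$ is heavy},\qquad \delta_R(u)\ge0\text{ for }R\in F.
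\end{equation}
Then $|\delta_R(u)|\le4$ for every $R$. By Lemma~\ref{l:local}(1), the $k+1$ integer points $\psi+ju$, where
$0\le j\le k$, all lie in $P$. This is a contradiction.

\smallskip
\emph{Step 1: a closed walk.}
A heavy edge $(p,q)$ is not outer, so it has a unit triangle $pqr$ on its left. Define its \defn{successor} to be
\[
(r,q)\quad\text{if }\ z(p,q)-z(p,r)>t,\qquad\qquad (p,r)\quad\text{otherwise}.
\]
The successor is heavy: in the first case by \eqref{T}, and in the second because $z(p,q)>2t$. It has the
triangle $pqr$ on its right. Iterating, we find a cyclic sequence $W$ of distinct heavy directed edges, each
followed by its successor. We view $W$ as a closed walk that crosses these edges from right to left.
It never leaves a unit triangle by the side through which it has just entered.

Put $u(p,q):=\mathbf 1_W(p,q)-\mathbf 1_W(q,p)$. The walk leaves each unit triangle as often as it enters it, so
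$u\in V_\Z$. The first two conditions in \eqref{eq:u} are clear.

\smallskip
\emph{Step 2: passing through a rhombus.}
Let $R=(p,q;r,r')$, with $r$ on the left of $(p,q)$. The walk leaves $R$ across the directed edges
$(p,r)$, $(r,q)$, $(q,r')$, $(r',p)$ shown in Figure~\ref{f:rh}, and enters across their reverses. Each passage
through $R$ uses two different sides. Since $\delta_R(u)=u(r,q)+u(r',p)$, a passage contributes $0$ to
$\delta_R(u)$ if these sides are opposite, and $\pm1$ otherwise.

Suppose that a passage contributes $-1$. After a half-turn of $R$, we may assume that it leaves across $(p,r)$,
and enters across $(q,r)$ or $(p,r')$. In the first case, $(p,r)$ is the successor of $(q,r)$. This means that
$z(q,r)-z(q,p)>t$, so $\delta_R(\psi)>t$ by \eqref{R} with $p$ and $q$ exchanged. In the second case, $(p,r')$
is heavy and $(p,r)$ is the successor of $(p,q)$. So $z(p,r')>2t$ and $z(p,q)-z(p,r)\le t$, and again
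$\delta_R(\psi)>t$ by \eqref{R}.

Thus every passage through a rhombus of $F$ contributes $0$ or $1$, and \eqref{eq:u} holds. If $u\ne0$, we are done.

\smallskip
\emph{Step 3: the case $u=0$.}
Let $E$ be the set of edges crossed by $W$. Each of them is crossed both ways, so it is heavy in both
directions. For $R\in F$, the contributions are nonnegative and sum to zero. Hence every passage through $R$
joins two opposite sides, and crosses the diagonal.

We claim that $(E,F)$ is admissible. Conditions (a) and (b) are now immediate. Suppose that two rhombi of $F$
share a unit triangle $pqr$ and have diagonals $pq$ and $pr$. Every visit of $W$ to this triangle uses both
diagonals. So the common side $qr$ is not in $E$, which proves~(c).

The diagonals of crossings lie in $E$. By Lemma~\ref{l:cycle}, there is a nonzero integer vector in $U(E,F)$
with entries in $[-2,2]$. It is supported on $E$, so it satisfies \eqref{eq:u}.
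\end{proof}

\begin{lemma}\label{l:slopes}
We have $z<M$ on all directed edges, where $M:=2^{13k-10}$.
\end{lemma}

\begin{proof}
Let $S$ be the set of values of $z$ on the edges of $K_\phi$, in both directions. By
Lemma~\ref{l:transport}(1), \eqref{eq:euler} and Lemma~\ref{l:lattice}, we have $|S|\le6(k-1)$. Outside
$E_\phi$ we have $z=0$. On the diagonal of a crossing $(p,q;r,r')$, observation (ii) gives
\begin{equation}\label{eq:diag}
\sigma(p,q)\,=\,\sigma(p,r)+\sigma(p,r'),
\end{equation}
and hence $z(p,q)=z(p,r)+z(p,r')$. So every nonzero value of $z$ lies in $[s,2s]$ for some $s\in S$.

For $t=4^{i+1}k$ with $0\le i\le6(k-1)$, the intervals $(t/2,2t]$ are disjoint, so one of them misses~$S$.
For this $t$, the function $z$ takes no value in $(t,2t]$. Lemma~\ref{l:gap} gives
$z\le t\le2^{12k-10}k<M$.
\end{proof}

\section{Proof of Main Lemma~\ref{l:main}}\label{s:main}

If $k=0$, then every $\cH_N$ is empty by Lemma~\ref{l:lattice}. Assume that $k\ge1$.

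\begin{lemma}\label{l:family}
Let $\cS\subseteq\cH_N$ be nonempty, let $(E,F)$ be as in Lemma~\ref{l:adm}, and let $h=\dim U(E,F)$. Then
\[
|\cS|\ \le\ k\,(2MN+1)^{8hM^2}.
\]
\end{lemma}

\begin{proof}
Mark all forks of $K(E,F)$, and for each circle mark a unit triangle containing one of its edges.
By \eqref{eq:euler}, at most $2h$ triangles are marked. For each $\phi\in\cS$, choose an integer point
$\psi\in Z_\phi$; at most $k$ different points occur. By Lemma~\ref{l:transport}(2), the hive $\phi$ is determined
by $\psi$ and the slopes of $w=\phi-\psi$ in the marked triangles.

Consider a marked triangle $pqr$, and normalize $w(p)=0$. There $w$ is concave, so it is the minimum of its
affine pieces, and distinct pieces have distinct gradients. By \eqref{eq:tri} and Lemma~\ref{l:slopes}, the slopes
of a piece in the directions $q-p$ and $r-p$ are integers of absolute value less than $M$. This leaves at most
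$4M^2$ gradients.

Each piece $\ell$ agrees with $w$ at a vertex $y$ of a small triangle. Both $w(y)$ and $\ell(y)-\ell(p)$ lie in
$\frac1N\Z$ and have absolute value less than $M$. Also $\ell(p)\ge w(p)=0$. Therefore
$\ell(p)\in\frac1N\Z\cap[0,2M)$. So each gradient is either absent or occurs with one of $2MN$ constants, and
there are at most $(2MN+1)^{4M^2}$ possibilities for $w$ on this triangle.
\end{proof}

We apply this lemma twice. First, divide $\cH_N$ into classes according to the pair $(E_\phi,F_\phi)$. The number
of classes is bounded independently of $N$, and each has $h\le k-1$ by Lemma~\ref{l:lattice}. Hence
\begin{equation}\label{eq:growth}
f_\Gamma(N)\,=\,O\bigl(N^{8kM^2}\bigr),
\end{equation}
with an implied constant depending on $\Gamma$. The estimate also holds for the conjugate network, since
$f_{\Gamma'}(1)=k$. By \eqref{eq:count}, $f_{\Gamma'}$ is the Ehrhart function of the rational polytope $P$.
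We conclude that
\begin{equation}\label{eq:dimP}
\dim P\ \le\ 8kM^2.
\end{equation}

Second, to remove the dependence on $\Gamma$, take $\cS=\cH_N$. Let $\psi^*\in P$ be the average of $\bphi$ over
all $\phi\in\cH_N$. Then $\delta_R(\psi^*)>0$ for every $R\notin F$. If an edge of $E$ lies on a side of a panel,
then some $\phi$ is not affine on it. The slope of $\bphi$, and hence that of $\psi^*$, is then in the interior of
the range. Vectors of $U(E,F)$ vanish on all other edges on the sides, since these are not diagonals.

Thus $\psi^*+\varepsilon u\in P$ for every $u\in U(E,F)$ and all small $\varepsilon$. So $h\le\dim P$, and
Lemma~\ref{l:family} together with \eqref{eq:dimP} gives
\[
f_\Gamma(N)\ \le\ k\,(2MN+1)^{64kM^4}.
\]
Finally, $k\le(N+1)^k$ and $2MN+1\le(N+1)^{13k}$, while $k+13k^2\,2^{52k-34}\le2^{54k}$. \qed

\section{Proof of Lemma~\ref{l:three}}\label{s:three}

\subsection{Redundant inequalities}
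For $\phi\in\cH_N$, let $Z^\circ_\phi$ be the set of all $\psi\in\bphi+U_\phi$ such that $z_\psi\ge0$ in both
directions on the edges of $K_\phi$. By Lemma~\ref{l:transport}(1), this imposes two inequalities for each branch.
Note that a point $\psi\in\bphi+U_\phi$ is integral as soon as $z_\psi$ is an integer on each branch.

\begin{lemma}\label{l:redundant}
The polytope $Z_\phi$ is cut out of $Z^\circ_\phi$ by the inequalities $\delta_R\ge0$ for the rhombi $R$ that
consist of two forks.
\end{lemma}

\begin{proof}
Let $\psi\in Z^\circ_\phi$ and $z=z_\psi$. Then $z=0$ outside $E_\phi$, and $z\ge0$ on the diagonals of crossings by
\eqref{R}. So $z\ge0$ everywhere. The rhombi of $F_\phi$ are flat for $\psi$.

Let $R=(p,q;r,r')\notin F_\phi$, where $pqr$ is not a fork. After exchanging $p$ and $q$ if necessary, either
$pq\notin E_\phi$, or $qr\notin E_\phi$, or $pr$ is the diagonal of a crossing. In each case $z(p,q)\le z(p,r)$.
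This is trivial in the first case, follows from \eqref{T} in the second, and follows from \eqref{R} for the crossing
in the third. Now \eqref{R} gives $\delta_R(\psi)\ge0$.
\end{proof}

For the rest of this section let $k=3$, so that $h_\phi\le2$.

\subsection{Skeletons of cycle rank two}

\begin{lemma}\label{l:rank2}
If $h_\phi=2$, then $\phi$ is determined by $\sigma$ and $\bphi$.
\end{lemma}

\begin{proof}
The pair $(\sigma,\bphi)$ determines $K_\phi$, $Z_\phi$ and $Z^\circ_\phi$. By Lemma~\ref{l:lattice}, $Z_\phi$ is a
triangle whose only integer points are its vertices. The skeleton is a pair of circles, a \defn{dumbbell} (two
disjoint cycles joined by a branch), or a \defn{theta graph} (two forks joined by three branches).

Suppose that it is a theta graph, and let $T$ be a fork. A circulation can be prescribed freely on the sides of
$T$, subject to conservation. So every gradient of $\phi$ in $T$ is the gradient on $T$ of a unique
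$\psi\in\bphi+U_\phi$. All branches meet $T$, and \eqref{eq:tri} shows:
\begin{itemize}
\item[$(*)$] distinct gradients of $\phi$ in $T$ give distinct integer points of $Z^\circ_\phi$.
\end{itemize}
We will also use the fact that if two small triangles of a panel have the same gradient, then $\phi$ is affine on
their convex hull.

\smallskip
\emph{Case 1: $Z_\phi=Z^\circ_\phi$.}
For two circles or a dumbbell, $Z^\circ_\phi$ is a parallelogram. So $K_\phi$ is a theta graph. By $(*)$, the hive
$\phi$ has at most three gradients in each fork. The gradients at the three corners are distinct, since all three
sides lie in $E_\phi$. Hence $\phi$ is the minimum of the three affine pieces at the corners, which are determined
by $\sigma$ and $\bphi$. Now apply Lemma~\ref{l:transport}(2) with $\psi=\bphi$.

\smallskip
\emph{Case 2: $Z_\phi\ne Z^\circ_\phi$.}
By Lemma~\ref{l:redundant}, the two forks form a rhombus $R=(p,q;r,r')$, we have
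$Z_\phi=Z^\circ_\phi\cap\{\delta_R\ge0\}$, and $\delta_R$ is negative somewhere on $Z^\circ_\phi$.
One branch is the edge $pq$. The other two join the four sides of $R$ in pairs.

Write $z=z_\psi$ for a variable point $\psi\in\bphi+U_\phi$. If a branch joined the opposite sides $rq$ and $pr'$, then
$z(r,q)=z(p,r')$ by Lemma~\ref{l:transport}(1), and $\delta_R$ would be constant. This is impossible. So one of the
following holds identically:
\begin{align*}
\text{dumbbell:}&\qquad z(r,q)=z(r,p),\quad z(r',p)=z(r',q);\\
\text{theta graph:}&\qquad z(r,q)=z(r',q),\quad z(r',p)=z(r,p).
\end{align*}
In both cases $x:=z(r,q)$ and $y:=z(r',p)$ are coordinates on $\bphi+U_\phi$, in which the integer points form
$\Z^2$. The last two formulas defining $\delta_R$ give
\[
\delta_R=c-x-y,\qquad\text{where}\quad c=\sigma(r,q)+\sigma(r',p)=\sigma(r,p)+\sigma(r',q).
\]
Put $n_1:=n(rq)\ge1$ and $n_2:=n(r'p)\ge1$. By \eqref{eq:rho}, we have $c\ge\max(n_1,n_2)$. We claim that
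$n_1=n_2=1$.

For a dumbbell, $Z^\circ_\phi=[0,n_1]\times[0,n_2]$. So $Z_\phi$ contains $n_1+n_2+1$ integer points on the axes,
and the claim follows.

For a theta graph, $Z^\circ_\phi$ is the part of this rectangle where $a\le y-x\le b$, for some integers $a<b$
coming from the branch $pq$. Apply $(*)$ to the corners of $pqr$. The corner $r$ gives the point $(0,0)$, so
$a\le0\le b$. The corner $q$ gives a point with $z(q,r)=z(q,p)=0$. This point has $x=n_1$, and lies in $Z_\phi$ by
\eqref{R}. Similarly, the corner $p$ gives an integer point of $Z_\phi$ with $y=n_2$.

Since $a\le0\le b$ and $a<b$, every nonzero integer point $(x,y)$ of $Z_\phi$ has $(x-1,y)$ or $(x,y-1)$ in
$Z_\phi$. So it is joined to the origin by a path of $x+y+1$ integer points of $Z_\phi$. There are only three
integer points, and they are not collinear. Hence $x,y\le1$, which proves the claim.

As $\delta_R$ is negative somewhere on $[0,1]^2$, we get $c=1$. By \eqref{eq:rho}, the slopes of $\phi$ in $R$ take
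at most two values in each of the directions $q-r$ and $p-r$. So $\phi$ has at most four gradients in $R$.
Choose a small triangle at each corner of $R$. Their gradients are distinct: five of the six pairs of corners are
joined by edges of $E_\phi$, and the slopes in direction $q-r$ at $r$ and $r'$ differ by $c=1$. Hence on $R$ the hive
$\phi$ is the minimum of these four pieces, and we conclude as in Case~1.
\end{proof}

\subsection{Quadratic growth}
If $h_\phi=0$, then $E_\phi=\varnothing$, so $\phi\in\cH_1$ by observation (i). This accounts for three hives.

If $h_\phi=1$, then $K_\phi$ is a circle, and $n(pq)$ has a constant value $n$ on it. By Lemma~\ref{l:redundant},
$Z_\phi$ is the segment $0\le z_\psi\le n$, which has $n+1$ integer points. So $n\le2$. By
Lemma~\ref{l:transport}(2), the hive $\phi$ is determined by $\sigma$, $F_\phi$, an integer point $\psi\in Z_\phi$,
and one profile of $\phi-\psi$. The first three have boundedly many possibilities. The profile is a weakly
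decreasing sequence of $N$ integers with a given first term and total drop $n$, so it has $O(N^2)$ possibilities.

If $h_\phi=2$, then $\bphi$ is a point of $\frac1NV_\Z$ in the triangle $\mathrm{conv}(\cH_1)$. There are $O(N^2)$
such points, so Lemma~\ref{l:rank2} gives $O(N^2)$ hives. Altogether, $f_\Gamma(N)=O(N^2)$.

\subsection{The value at two}
Let $N=2$. A lattice triangle with no integer points besides its vertices is unimodular, so it has no half-integer
point in its interior. Since $\bphi$ is in the relative interior of $Z_\phi$, the case $h_\phi=2$ does not occur.

Suppose that $h_\phi=1$, and let $\psi,\psi'\in\cH_1$ be the endpoints of $Z_\phi$. We show that the unordered pair
$\{\psi,\psi'\}$ determines $\phi$. Each edge consists of two small edges, so $z_{\bphi}=n/2$ on the circle. Hence
$\bphi=(\psi+\psi')/2$, which determines $F_\phi$. The crossings are the rhombi of $F_\phi$ on all four sides of which
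$\psi$ and $\psi'$ differ. On every edge other than the diagonal of a crossing we have $\sigma=\max(\psi,\psi')$,
and on these diagonals $\sigma$ is given by \eqref{eq:diag}. Finally, $\sigma$ determines $\phi$, because for $N=2$
every vertex of a small triangle lies on an edge.

Therefore $f_\Gamma(2)\le3+\binom32=6$. \qed

\section{Proofs of Theorems~\ref{t:finite}, \ref{t:k3} and~\ref{t:quiver}}\label{s:thms}

\subsection{From quivers to networks}

\begin{lemma}\label{l:quiver}
Every function $f_{Q,\beta,\theta}$ equals $f_\Gamma$ for some network $\Gamma$.
\end{lemma}

\begin{proof}
Delete the vertices with $\beta(x)=0$. An isolated vertex then contributes a factor $0$ or $1$ independent of $N$,
and the constant functions $0$ and $1$ are stretched LR polynomials. So we may assume that no vertex is isolated.

Put $W_x:=\cc^{\beta(x)}$ and $\theta^\pm(x):=\max(\pm\theta(x),0)$. Let $\rho^\pm_x$ be the rectangle with $\beta(x)$
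rows of length $\theta^\pm(x)$. By the Cauchy formula, the coordinate ring of the representation space is
\[
\bigoplus_{(\la^a)}\ \bigotimes_{a:\,x\to y}S_{\la^a}W_x\otimes S_{\la^a}W_y^*\,,
\]
where $S_\la$ is the Schur functor and there is one partition $\la^a$ for each arrow $a$. Hence
\[
f_{Q,\beta,\theta}(N)=\sum_{(\la^a)}\prod_x\dim\Hom_{\GL(W_x)}
\Bigl(S_{N\rho^+_x}W_x\otimes\bigotimes_{a\text{ into }x}S_{\la^a}W_x,\
S_{N\rho^-_x}W_x\otimes\bigotimes_{a\text{ out of }x}S_{\la^a}W_x\Bigr).
\]

For each $x$, take a directed path with one node for each arrow at $x$, the incoming arrows first. Its first and
last wires are outer, with labels $\rho^+_x$ and $\rho^-_x$. For each arrow $x\to y$, add a wire from its node on the
path of $x$ to its node on the path of $y$. Put $m:=\sum_x\beta(x)\theta^+(x)$, and label each inner wire starting on
the path of $x$ by the rectangle with $\beta(x)$ rows of length $m$. This defines $\Gamma$.

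Expand both tensor products at $x$, one factor at a time, by the LR rule. The result is the sum defining
$c(N\Gamma)$, without the bound $Nm$ on the row lengths. This bound is automatic. Indeed, in a nonzero term the sizes
of the partitions form a nonnegative flow of total value $Nm$ on the acyclic graph $\Gamma$.
\end{proof}

\subsection{Conclusion of the proofs}
Let $f$ be $f^\nu_{\la,\mu}$ or $f_{Q,\beta,\theta}$, and let $k=f(1)$. Then $f$ is a polynomial \cite{DW02}, and
$f=f_\Gamma$ for some network. Main Lemma~\ref{l:main} gives $f(N)\le(N+1)^D$ with $D=2^{54k}$. In particular
$\deg f\le D$. So $f$ is determined by $f(1),\ldots,f(D+1)$, which are nonnegative integers bounded in terms of $k$.
This proves Theorem~\ref{t:finite} and Theorem~\ref{t:quiver}(1).

Now let $k=3$. By Lemma~\ref{l:three}, we have $\deg f\le2$. By \eqref{eq:count} applied to $\Gamma'$, the polynomial
$f$ is the Ehrhart function of a nonempty rational polytope, so $f(0)=1$. Therefore
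\[
f(N)\,=\,1+2N+a\binom N2,\qquad\text{where}\quad a=f(2)-5\in\Z.
\]
We have $a\ge0$ because $f(N)\ge0$ for large $N$, and $a\le1$ by Lemma~\ref{l:three}. The two values give $2N+1$ and
$\binom{N+2}2$. This proves Theorem~\ref{t:k3} and Theorem~\ref{t:quiver}(2). \qed

\section{Final remarks and open problems}\label{s:final}

\subsection{The degree}
By \eqref{eq:growth}, a stretched LR polynomial with $f(1)=k$ has degree at most $2^{27k}$. We do not expect this to be
close to the truth. Chindris, Derksen and Weyman \cite{CDW07} consider $\la=\mu=(3^n,2^n,1^n)$ and
$\nu=(4^n,3^{2n},2^n)$, for which
\[
f(1)=\binom{n+2}2\qquad\text{and}\qquad f(2)=\binom{n+5}5.
\]
They identify $f$ with the function $f_{Q,\beta,\theta}$ for the Kronecker quiver with three arrows and $\beta=(n,n)$,
which has degree $n^2+1$. So the degree can be $2k-O(\sqrt k)$, and $\max L(k)$ can be of order at least $k^{5/2}$.
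Is the degree always at most $2k$? Is $\max L(k)$ bounded by a polynomial in $k$? For the degree, the only exponential
loss in our proof occurs in Lemma~\ref{l:slopes}.

\subsection{Small coefficients}
The proofs of Lemmas~\ref{l:main} and~\ref{l:three} do not use the known cases $k\le2$. In fact, saturation and
Fulton's conjecture both follow from Lemma~\ref{l:lattice}. It would be interesting to determine all polynomials for
$k=4$ and $k=5$. With our method, this requires an analysis of skeletons of cycle rank three and four.

\end{document}
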